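\documentclass[12pt,a4paper]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\ve}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\qed}{\hfill $\square$}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\begin{center}
{\Large \bf Diffraction of domino tilings in space:}

\bigskip
{\Large \bf the Coulomb phase}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{8mm}
\begin{abstract}
Random domino tilings of 3-space have long been predicted to form a Coulomb
phase, with no crystalline order and with pinch points in the diffuse
scattering. We prove this, with the pinch point profile determined up to
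constant factors, for the cubic lattice in every dimension $d\geq 3$. The
close-packing limits of the monomer-dimer model are mixing measures of maximal
entropy. Their diffraction consists of the Bragg peaks of the average structure
and an absolutely continuous background. Near the corner of the Brillouin zone,
the background due to one domino orientation is bounded above and below by
multiples of the dipolar profile. The pinch point bounds also hold for the
limits of uniformly random tilings of tori.
\end{abstract}

\vspace{5mm}

\subsection*{Introduction}

Domino tilings of the plane are understood in great detail, because their
correlations are given by determinants \cite{KOS}. Baake and H\"offe \cite{BH}
used this to determine their diffraction. They split the autocorrelation into a
constant part, which produces the Bragg peaks, and a fluctuating part, whose
Fourier transform they showed to be a function. Ergodicity then carries the
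result from the ensemble to a typical tiling. For reversible Markov chains,
the same splitting gave them the diffuse background as a positive
superposition of Poisson kernels.

No exact solution is known for dominoes in space. Huse, Krauth, Moessner and
Sondhi \cite{HKMS} predicted, from a Gaussian field theory and from
simulations, that the uniform dimer model on $\ZZ^3$ is in a {\em Coulomb
phase}. The dimers should not crystallize, their correlations should be of
dipolar form, and the diffuse scattering should have {\em pinch points}.
The last statement means that, at small distance $q$ from the corner of the
Brillouin zone, the intensity scattered by the vertical dominoes is
proportional to
\begin{equation}\label{profile}
   \frac{q_1^2+q_2^2}{q_1^2+q_2^2+q_3^2}\, .
\end{equation}
Such singularities are expected for many systems with a local conservation law
\cite{Henley}, and they have been observed in spin ice \cite{Fennell}.

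The rigorous results closest to this problem concern other observables.
Salmhofer and Seiler \cite{SS} derived infrared bounds for monomers and
obtained their long-range order for $d\geq4$. Taggi \cite{Taggi} treated the
positivity of the monomer correlation for $d\geq3$, and Quitmann and Taggi
\cite{QT} the macroscopic loops of the double-dimer model. Chandgotia,
Sheffield and Wolfram \cite{CSW} established a large deviation principle in
three dimensions. To our knowledge, neither the decay of the correlations
between dimers, nor their spectral type, nor a bound of the form
(\ref{profile}) has been proved for $d\geq3$.

We settle these three questions by following the scheme of \cite{BH}, with
inequalities in the place of determinants. The Poisson kernel formula plays a
central part, because successive layers of a tiling behave like a reversible
Markov chain. It turns an upper bound and an averaged lower bound into the
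pointwise profile (\ref{profile}), up to constant factors.

Several of the tools are classical. Gaussian domination is due to Fr\"ohlich,
Simon and Spencer \cite{FSS}, see also \cite{FILS}, and was applied to monomers
in \cite{SS}. Its combination with a nearest neighbour sum rule follows
\cite{KLS,SS}. We also use a path identity of Heilmann and Lieb \cite{HL},
disagreement paths in the spirit of van den Berg \cite{vdB}, and the
uncertainty principle in the way Pitaevskii and Stringari \cite{PS} use it for
Bose fluids. Three steps appear to be new. The first is a sharper infrared
bound for monomers, obtained from unitary matrices on the edges. The second
converts this bound into mixing. The third is an infrared bound for the dimers
themselves, although the model has no interaction between them.

The article is organized as follows. After recalling the necessary diffraction
theory and defining the ensembles, we estimate the correlations of vacancies
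and deduce mixing. The main Section determines the spectral type
(Theorem~\ref{type}) and the pinch points (Theorem~\ref{pinch}). An Addendum
treats tori without vacancies, and the Outlook lists what remains open.

\subsection*{Recollections and notation}

Throughout, $d\geq3$. The letters $c,C$ denote positive constants that depend
on $d$ only and may change from line to line.

\subsubsection*{Correlations and diffraction}

We identify a domino tiling with a perfect matching of $\ZZ^d$. Let $n_j(x)$ be
$1$ if the edge $\{x,x+e_j\}$ carries a dimer, and $0$ otherwise. Every site is
covered once, so
\begin{equation}\label{cover}
   \sum_{j=1}^d \bigl(n_j(x)+n_j(x-e_j)\bigr) \; = \; 1 .
\end{equation}
With $(-1)^x:=(-1)^{x_1+\dots+x_d}$, this says that the flux
$(-1)^x\bigl(n_j(x)-\frac1{2d}\bigr)$ is free of divergence.

Let $\mu$ be a probability measure on tilings that is invariant under all
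symmetries of $\ZZ^d$. Then $\EE\, n_j(x)=1/2d$, and
\begin{equation}
   C_{ij}(x) \; := \; \Cov\bigl(n_i(0),n_j(x)\bigr)
             \; = \; \int e^{\ii k\cdot x}\,\sigma_{ij}(dk)
\end{equation}
for a positive semidefinite matrix of measures $\sigma_{ij}$ on
$(\RR/2\pi\ZZ)^d$. We write $dk$ for normalized Haar measure on such tori, and
$s_{ij}$ for the density of the absolutely continuous part of $\sigma_{ij}$.

Put a scatterer of strength $h_j\in\CC$ at the centre of each domino of
direction $j$, and call the resulting Dirac comb $\omega$. If $\mu$ is ergodic,
the pointwise ergodic theorem shows that its autocorrelation
\cite{Hof,BH} almost surely exists and equals
\begin{equation}\label{auto}
   \gamma_\omega \; = \; \sum_{i,j}\overline{h_i}\,h_j\sum_{x\in\ZZ^d}
   \Bigl(\frac1{4d^2}+C_{ij}(x)\Bigr)\,\delta_{x+(e_j-e_i)/2}\, .
\end{equation}
The diffraction measure is $\hat\gamma_\omega$, taken with the kernel
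$e^{-2\pi\ii x\cdot y}$.

We shall also need the Markov formula of \cite{BH} in integral form. If $\nu$
is a finite positive measure on $(-1,1)$, the numbers
$\int\lambda^{|t|}\nu(d\lambda)$, $t\in\ZZ$, are the Fourier coefficients of
the function
\begin{equation}\label{poisson}
   \vartheta\;\longmapsto\;\int
   \frac{1-\lambda^2}{1-2\lambda\cos\vartheta+\lambda^2}\;\nu(d\lambda).
\end{equation}
Finally, we set $\bs\pi=(\pi,\dots,\pi)$ and
\[
   \chi(k)=\frac1d\sum_{i=1}^d\cos k_i ,\qquad
   \ve(k)=2d\,\bigl(1-\chi(k)\bigr),\qquad
   \ve_j(k)=2\sum_{i\neq j}(1-\cos k_i).
\]

\subsubsection*{The ensembles}

Let $L\geq4$ be even and $0\leq m\leq1$. The measure $\mu_{L,m}$ gives each
matching of the torus $(\ZZ/L\ZZ)^d$ a weight $m^{N}$, where $N$ is the number
of uncovered sites (monomers, or vacancies). Let $Z$ be the partition function,
$Z(A)$ the one with the set of sites $A$ deleted, and $a(A)=Z(A)/Z$.

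A {\em close-packing state} is a weak limit of $\mu_{L,m}$ along a sequence
with
\begin{equation}\label{regime}
   L\to\infty,\qquad m\to0,\qquad mL^d\to\infty .
\end{equation}
Such limits exist by compactness. They include those where first $L\to\infty$
and then $m\to0$.

Introduce commuting symbols $\phi_x$ with $\phi_x^2=0$, and write
$\phi^A=\prod_{x\in A}\phi_x$. Then $Z(A)$ is the coefficient of
$\prod_x\phi_x$ in
\begin{equation}\label{algebra}
   \phi^A\,\prod_x(1+m\phi_x)\prod_{\{x,y\}\text{ edge}}(1+\phi_x\phi_y).
\end{equation}
We extend $\langle\phi^A\rangle:=a(A)$ to a linear functional. Put
\[
   M=\langle\phi_x\rangle,\qquad \rho=\langle\phi_x\phi_{x+e_j}\rangle,\qquad
   F(x)=\langle\phi_0\phi_x\rangle-M^2 .
\]
Here $mM$ is the probability of a monomer and $\rho$ that of a dimer, so
\begin{equation}\label{sumrule}
   mM+2d\rho \; = \; 1 .
\end{equation}
Note that $F(0)=-M^2$. The transform $\hat F(k)=\sum_xF(x)e^{-\ii k\cdot x}$,
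$k\in\frac{2\pi}L\ZZ^d$, is real and even. Let $s^L_{jj}(k)$ be the
corresponding transform of the covariance of $n_j$. If $\mu_{L,m}$ converges,
the measures $L^{-d}\sum_ks^L_{jj}(k)\delta_k$ converge weakly to $\sigma_{jj}$.

A {\em cut} consists of two antipodal hyperplanes that bisect edges and are
perpendicular to a coordinate axis. It divides the torus into two halves, which
are exchanged by a reflection $\theta$. Consider a family $u=(u_p)$ of
parameters, each of which is attached to an edge or a plaquette and has a
distinguished trivial value. Assume that each $p$ either lies in one half or is
split by the cut. We write $u^\pm$ for the family that agrees with $u$ in one
half, is its mirror image in the other half, and is trivial across the cut. The
following argument is standard, compare \cite{FILS}.

\begin{lemma}\label{max}
Let $z$ be a function of such families for which $|z|$ attains its maximum.
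Suppose that every $p$ is split by a cut for which
$|z(u)|^2\leq z(u^+)\,z(u^-)$ holds for all $u$. Then $|z|$ is maximal at the
trivial family.
\end{lemma}
{\sc Proof}: Choose a maximizer with as few non-trivial entries as possible. If
$u_p$ is non-trivial, take a cut that splits $p$. Both $u^+$ and $u^-$ are
maximizers, and one of them has fewer non-trivial entries than $u$. \qed

\subsection*{Intermezzo: Vacancies and mixing}

Our first estimate improves the infrared bound of \cite{SS} by the factor
$1-2\rho$. This factor is what allows us to include $d=3$.

\begin{prop}\label{ir}
For all $L$ and $m$,
\begin{equation}\label{irbound}
   -\frac{1-2\rho}{\ve(k-\bs\pi)}\;\leq\;\hat F(k)\;\leq\;
    \frac{1-2\rho}{\ve(k)}\, ,
\end{equation}
where the first bound is for $k\neq\bs\pi$ and the second for $k\neq0$.
\end{prop}
{\sc Proof}: Orient the edges. For each edge $e=(x,y)$, choose a unitary matrix
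$U_e$ with indices in $\{0,1\}$, and replace the factor $1+\phi_x\phi_y$ in
(\ref{algebra}) by $\sum_{a,b}U_e(a,b)\,\phi_x^a\phi_y^b$. Let $z(U)$ be the
resulting partition function. The trivial value is the unit matrix, and the
trivial family gives $Z$. For any cut,
\[
   z(U) \; = \; \sum_{\eta,\eta'}\Phi(\eta)\,
   \Bigl(\prod_{e\text{ across}}U_e(\eta^{}_e,\eta'_e)\Bigr)\,\Phi'(\eta'),
\]
up to the transposition of some $U_e$. Here $\Phi(\eta)$ and $\Phi'(\eta')$ are
the partition functions of the two halves, with the boundary sites marked by
$\eta$ and $\eta'$ deleted. The matrix in the middle is unitary. Therefore
$|z(U)|^2\leq\|\Phi\|^2\|\Phi'\|^2=z(U^+)z(U^-)$, where the mirror image
includes complex conjugation. Lemma~\ref{max} gives $|z(U)|\leq Z$.

For real numbers $g_e$ and $t$, we use the edge factors
\[
   (1+\phi_x\phi_y)\bigl(\cos tg_e+D_e\sin tg_e\bigr),
\]
with either $D_e=\phi_x-\phi_y$ for all $e$, or $D_e=\ii(\phi_x+\phi_y)$ for
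all $e$. Both choices come from unitary matrices, and both satisfy
$D_e^2=-2\phi_x\phi_y$. With $\Xi=\sum_eg_eD_e$, we obtain
\[
   z/Z \; = \; 1+t\langle\Xi\rangle+\tfrac{t^2}2
   \bigl(\langle\Xi^2\rangle-(1-2\rho)\|g\|^2\bigr)+O(t^3).
\]
The number $\langle\Xi\rangle$ is zero or purely imaginary, and
$\langle\Xi^2\rangle$ is real. So $|z|\leq Z$ implies
\[
   \langle\Xi^2\rangle-\langle\Xi\rangle^2\;\leq\;(1-2\rho)\,\|g\|^2 .
\]

Now let $f_x=\cos(k\cdot x)$. In the first case, take $g_e=f_x-f_y$. Then
$\Xi=\ve(k)\sum_xf_x\phi_x$ and $\|g\|^2=\ve(k)\|f\|^2$, which gives the upper
bound. In the second case, take $g_e=f_x+f_y$. Then
$\Xi=\ii\,\ve(k-\bs\pi)\sum_xf_x\phi_x$ and $\|g\|^2=\ve(k-\bs\pi)\|f\|^2$,
which gives the lower bound. \qed \smallskip

To control the modes $0$ and $\bs\pi$, we use the identity of Heilmann and Lieb
\cite{HL},
\[
   Z(\{x\})Z(\{y\})-Z\,Z(\{x,y\})\;=\;\sum_{P:x\to y}(-1)^{|P|-1}Z(P)^2
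   \qquad(x\neq y).
\]
The sum runs over self-avoiding paths, and $|P|$ is the number of sites of $P$.
(Exchanging two matchings along the alternating path that starts at $x$ cancels
all pairs for which this path does not end at $y$.) Since the torus is
bipartite,
\begin{equation}\label{paths}
   G(x)\;:=\;-(-1)^xF(x)\;=\;\sum_{P:0\to x}a(P)^2\;\geq\;0 ,
\end{equation}
and this also holds for $x=0$. Once the origin is deleted, every matching has
one more odd than even monomer. For $m>0$, this gives
$m\sum_x(-1)^x\langle\phi_0\phi_x\rangle=-M$, and hence
\begin{equation}\label{ward}
   |\hat F(k)|\;\leq\;\sum_xG(x)\;=\;M/m\qquad\text{for all }k .
\end{equation}

The next result is a form of monomer long-range order, compare
\cite{SS,Taggi}. We give a separate proof that is adapted to (\ref{regime}).
Define
\[
   I_d=\int\frac{|\chi|}{1-|\chi|}\,dk,\qquad
   b_d=\frac1{2d}\Bigl(1-\bigl(1-\tfrac1d\bigr)I_d\Bigr).
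\]

\begin{prop}\label{lro}
One has $b_d>0$. Along any sequence with (\ref{regime}), $M$ stays bounded,
$\rho\to1/2d$, and $\liminf M^2\geq b_d$.
\end{prop}
{\sc Proof}: The function $1/\ve$ is integrable for $d\geq3$, and its Riemann
sums over $k\neq0$ converge to its integral. By (\ref{irbound}) and
(\ref{ward}),
\[
   M^2\;=\;-L^{-d}\sum_k\hat F(k)\;\leq\;C+\frac{M}{mL^d}\, .
\]
So $M$ is bounded, $\rho\to1/2d$ by (\ref{sumrule}), and $L^{-d}\hat F(k)\to0$
for $k=0$ and $k=\bs\pi$. By symmetry,
\begin{equation}\label{nn}
   \rho-M^2\;=\;F(e_1)\;=\;L^{-d}\sum_k\chi(k)\hat F(k).
\end{equation}
For $k\neq0,\bs\pi$, we use the upper bound in (\ref{irbound}) where $\chi>0$
and the lower bound where $\chi<0$. This gives
\[
   \chi\hat F\;\leq\;\frac{1-2\rho}{2d}\,\frac{|\chi|}{1-|\chi|}\, ,
\]
whence $\liminf M^2\geq b_d$.

It remains to estimate $I_d$. Put
$r_d=\int\chi^2(1-\chi^2)^{-1}dk=\int(1-\chi)^{-1}dk-1$. This is the expected
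number of returns of the simple random walk. By the Cauchy--Schwarz inequality,
\[
   I_d\;=\;r_d+\int\frac{|\chi|}{1-\chi^2}\,dk\;\leq\;r_d+\sqrt{r_d(1+r_d)}\, .
\]
The classical values are $r_3=0.516\ldots$ and $r_4=0.239\ldots$
\cite{Watson,Montroll}, and $r_d$ decreases with $d$ by Jensen's inequality.
Thus $I_3<1.41<3/2$, and $I_d<0.81$ for $d\geq4$. In all cases, $b_d>0$.
\qed \smallskip

Formula (\ref{paths}) has a second use. It shows that the infrared bound
controls the alternating paths along which two matchings differ.

\begin{prop}\label{mix}
Every close-packing state $\mu$ is a measure on domino tilings that is
invariant under all symmetries of $\ZZ^d$, has maximal entropy, and is mixing.
\end{prop}
{\sc Proof}: The symmetry is inherited from the tori, and the monomer density
$mM$ tends to zero.

Let $s_*$ be the topological entropy of the domino tilings. Take a tiling of
$\ZZ^d$ and keep only the dimers inside a cube of side $L$. This gives a
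matching of the torus with $O(L^{d-1})$ monomers, and at least
$\exp(s_*L^d-O(L^{d-1}))$ matchings arise in this way. Since
$L^{-d}\leq m\leq1$ eventually, the entropy of $\mu_{L,m}$ is at least
$\log Z\geq(s_*-o(1))L^d$. By subadditivity, the entropy per site of $\mu$ in
any fixed cube is at least $s_*$. So $\mu$ has maximal entropy.

Now let $\xi,\xi'$ be independent samples of $\mu_{L,m}$. The components of
their symmetric difference are alternating paths and cycles. Exchanging $\xi$
and $\xi'$ on some of the components preserves the joint weight. Let $f$ and
$g$ be real functions of the edges inside finite sets of sites $A$ and $B$.
Then
\[
   \Cov(f,g)\;=\;\tfrac12\,\EE\bigl[(f(\xi)-f(\xi'))(g(\xi)-g(\xi'))\bigr].
\]
If no component meets both $A$ and $B$, the exchange on all components that
meet $A$ reverses the sign of the first factor and preserves the second.
Consequently,
\[
   |\Cov(f,g)|\;\leq\;2\|f\|_\infty\|g\|_\infty
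   \sum_{x\in A,\,y\in B}\Pr(x\leftrightarrow y),
\]
where $x\leftrightarrow y$ means that $x$ and $y$ lie in one component.

Let $x$ and $y$ have distance at least $3$. If $x\leftrightarrow y$, the edges
of some self-avoiding path $P:x\to y$ belong alternately to $\xi$ and $\xi'$.
For given $P$, this has probability at most
$2a(P_1)a(P_2)\leq a(P_1)^2+a(P_2)^2$, where
\[
   (P_1,P_2)\;=\;
   \begin{cases}
      (P,\;P\setminus\{x,y\}), & |P|\text{ even},\\
      (P\setminus\{x\},\;P\setminus\{y\}), & |P|\text{ odd}.
   \end{cases}
\]
Each of these shortened paths determines $P$. Summation over $P$ and
(\ref{paths}) give
\begin{equation}\label{connect}
   \Pr(x\leftrightarrow y)\;\leq\;\sum_{x',y'}G(x'-y'),
\end{equation}
where $x'$ runs through $x$ and its neighbours, and $y'$ through $y$ and its
neighbours.

Pass to a subsequence along which the signed measures
$L^{-d}\sum_k\hat F(k)\delta_k$ converge. The modes $0$ and $\bs\pi$ are
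negligible by (\ref{ward}) and Proposition~\ref{lro}. By (\ref{irbound}), the
limit has a density whose modulus is at most the integrable function
$1/\ve(k)+1/\ve(k-\bs\pi)$. The Riemann--Lebesgue lemma shows that the
pointwise limit of $G$ vanishes at infinity. By (\ref{connect}), the covariance
under $\mu$ of $f$ and a distant translate of $g$ tends to zero. \qed

\subsection*{Domino tilings in three and more dimensions}

We can now turn to the dimers themselves.

\subsubsection*{The spectral type}

Gaussian domination normally needs an attractive coupling between the variables
to be estimated, and our dimers have none. However, two parallel dimers across
a cut cover the same four sites as two parallel dimers on either side of it.
Part of the weight of the first arrangement can therefore be read as an
attraction in the second.

\begin{prop}\label{upper}
For all $L$, $m$ and $j$, and all $k$ with $\ve_j(k)\neq0$,
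\begin{equation}\label{upperbound}
   s^L_{jj}(k)\;\leq\;\rho+\frac{4}{\ve_j(k)}\, .
\end{equation}
\end{prop}
{\sc Proof}: For an edge $e=\{x,x+e_j\}$, write $\psi_e=\phi_x\phi_{x+e_j}$.
Consider all pairs $p=(e,e')$ of such edges with $e'=e+e_i$ for some $i\neq j$.
For real $g_p$, with trivial value $0$, define
\[
   z(g)\;=\;\Bigl\langle\,\prod_p
   \exp\bigl(\tfrac14g_p(\psi_e-\psi_{e'})-\tfrac18g_p^2\bigr)\Bigr\rangle .
\]
This is a polynomial times a Gaussian, so $|z|$ attains its maximum. We claim
that $|z(g)|\leq z(0)=1$.

Take a cut perpendicular to a direction $i\neq j$. Let $\partial$ be the set of
sites of the first half that are adjacent to the cut, and put
$\tau_x=\phi_x\phi_{\theta x}$ for $x\in\partial$. The edges across the cut
contribute $\prod_{x\in\partial}(1+\tau_x)$ to (\ref{algebra}). The edges
$e=\{x,x'\}$ of direction $j$ within $\partial$ form disjoint cycles of length
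$L$, and they satisfy $\psi_e\psi_{\theta e}=\tau_x\tau_{x'}$. Since
$\tau_x^2=0$,
\begin{equation}\label{split}
   \prod_{x\in\partial}(1+\tau_x)\;=\;
   \Bigl(\,\sum_{A\subset\partial}r(A)\,\phi^A\phi^{\theta A}\Bigr)
   \prod_{e\subset\partial}\exp\bigl(\tfrac14\psi_e\psi_{\theta e}\bigr).
\end{equation}
Here $r(A)$ is the sum of $(-\frac14)^{|\mathcal M|}$ over all matchings
$\mathcal M$ inside $A$ that consist of edges of direction $j$. To see this,
multiply both sides by $\prod_e(1-\frac14\tau_x\tau_{x'})$.

The number $r(A)$ factorizes over the paths and cycles that make up $A$. A path
with $n$ sites contributes $(n+1)2^{-n}$, by the recursion
$u_n=u_{n-1}-\frac14u_{n-2}$ with $u_0=u_1=1$. A full cycle contributes
$u_L-\frac14u_{L-2}=2^{1-L}$. Hence $r(A)>0$ for all $A$.

Each exponential in (\ref{split}) belongs to one pair $p=(e,\theta e)$ across
the cut, after a change of sign of $g_p$ if necessary. As
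$\psi_e^2=\psi_{\theta e}^2=0$, its product with the corresponding factor of
$z(g)$ is
\[
   \exp\bigl(-\tfrac18(\psi_e-\psi_{\theta e}-g_p)^2\bigr)\;=\;
   \EE\exp\bigl(\tfrac{\ii}2\zeta_p(\psi_e-\psi_{\theta e}-g_p)\bigr),
\]
where the $\zeta_p$ are independent standard normal variables. All remaining
factors are real and belong to one of the halves. Thus
\[
   Z\,z(g)\;=\;\sum_Ar(A)\;\EE\Bigl[e^{-\frac{\ii}2\sum_p\zeta_pg_p}\,
   \Phi(A,\zeta)\,\overline{\Phi'(A,\zeta)}\Bigr].
\]
Here $\Phi(A,\zeta)$ is the partition function of the first half with
$\phi^A\exp(\frac{\ii}2\sum_p\zeta_p\psi_e)$ inserted, and $\Phi'$ is the same
expression for the mirror image of the second half. The Cauchy--Schwarz
inequality gives $|z(g)|^2\leq z(g^+)z(g^-)$. Every pair $p$ is split by such a
cut, so the claim follows from Lemma~\ref{max}.

Let $\Xi=\sum_pg_p(\psi_e-\psi_{e'})$, which has $\langle\Xi\rangle=0$. The
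second order of $z(tg)\leq1$ is $\langle\Xi^2\rangle\leq4\|g\|^2$. Take
$g_p=f_e-f_{e'}$, where $f_e=\cos(k\cdot x)$ for $e=\{x,x+e_j\}$. Then
$\Xi=\ve_j(k)\sum_ef_e\psi_e$ and $\|g\|^2=\ve_j(k)\|f\|^2$. For $e\neq e'$,
$\langle\psi_e\psi_{e'}\rangle$ is the probability that both edges are
occupied, while $\psi_e^2=0$. As $\sum_ef_e=0$, we get
\[
   \Bigl\langle\bigl(\textstyle\sum_ef_e\psi_e\bigr)^2\Bigr\rangle
   \;=\;\bigl(s^L_{jj}(k)-\rho\bigr)\|f\|^2 ,
\]
and (\ref{upperbound}) follows. \qed \smallskip

This yields the counterpart in space of the theorem on planar dominoes in
\cite{BH}.

\begin{theorem}\label{type}
Let $d\geq3$, and let $\mu$ be a close-packing state. All $\sigma_{ij}$ are
absolutely continuous, and
\begin{equation}\label{sbound}
   s_{jj}(k)\;\leq\;\frac1{2d}+\frac4{\ve_j(k)}\qquad\text{almost everywhere}.
\end{equation}
For $\mu$-almost every tiling, the diffraction measure exists and has no
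singular continuous part. Its pure point part is
\begin{equation}
   (\hat\gamma_\omega)_{pp}\;=\;\frac1{4d^2}\sum_{y\in\ZZ^d}\;
   \Bigl|\sum_{j=1}^d(-1)^{y_j}h_j\Bigr|^2\,\delta_y\, ,
\end{equation}
and its absolutely continuous part has the density
$\sum_{i,j}\overline{h_i}\,h_j\,e^{\ii\pi(y_i-y_j)}s_{ij}(2\pi y)$.
\end{theorem}
{\sc Proof}: By Proposition~\ref{upper}, $\sigma_{jj}$ is absolutely continuous
and satisfies (\ref{sbound}) outside the circle
$\ell_j=\{k:k_i=0\text{ for all }i\neq j\}$. By Wiener's lemma,
$\sigma_{jj}(\ell_j)$ is the mean of $C_{jj}(x)$ over the hyperplane $x_j=0$.
This mean vanishes, because $C_{jj}(x)\to0$ by Proposition~\ref{mix}. So the
diagonal entries are absolutely continuous, and by positive semidefiniteness
all entries are.

Since $\mu$ is mixing, it is ergodic, and (\ref{auto}) applies. Poisson's
summation formula turns the constant part of (\ref{auto}) into the stated Bragg
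peaks. The remaining part transforms into the stated density.
\qed \smallskip

In particular, there is no columnar order, which would produce Bragg peaks at
$y=e_j/2$. If only the dominoes of direction $d$ scatter, with unit strength,
the diffuse intensity is $s_{dd}(2\pi y)$. We now determine its shape near the
zone corner.

\subsubsection*{Pinch points}

Write $k=\bs\pi+q$, where $q=(q',q_d)\in[-\pi,\pi]^d$ and $q'\in\RR^{d-1}$, and
similarly $k=(k',k_d)$. The dimers that cross one horizontal hyperplane have the
structure factor
\[
   S^L(k')\;=\;L^{-1}\sum_{k_d}s^L_{dd}(k',k_d).
\]
In infinite volume, we put $S(k')=\int s_{dd}(k',k_d)\,dk_d$.

\begin{prop}\label{lower}
For all $L$ and $m$, and all $q'\neq0$, one has $S^L(k')\geq cM^2|q'|$.
\end{prop}
{\sc Proof}: Take the cut perpendicular to $e_d$ whose first hyperplane passes
between the layers $0$ and $1$. Index the $N=L^{d-1}$ edges through this
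hyperplane by $x\in(\ZZ/L\ZZ)^{d-1}$. Let $W(\eta,\eta')$ be the partition
function of one half, with the sites marked by $\eta$ deleted on the first face
and those marked by $\eta'$ on the second. Both halves give the same matrix. So
$R=WW^t/Z$ is a positive semidefinite matrix of trace one on
$(\CC^2)^{\otimes N}$.

Let $J^\pm_x$ raise and lower $\eta_x$, and put
\[
   n_x=J_x^+J_x^-,\qquad X_x=J_x^++J_x^-,\qquad Y_x=\ii(J_x^+-J_x^-).
\]
Then $[n_x,Y_x]=\ii X_x$ and $[n_x,X_x]=-\ii Y_x$. Under $R$, functions of the
$n_x$ have the same expectations as the corresponding functions of the
$n_d(x,0)$. Inserting $J_x^+$ deletes the end point of the edge $x$ in one
half, and inserting $J_x^-$ deletes its end point in the other half. Hence
$\Tr RX_x=2M$ and
\begin{equation}\label{yy}
   \Tr RY_xY_y\;=\;2F(x-y,1)-2F(x-y,0)+(1-2\rho)\,\delta_{xy}\, .
\end{equation}
For $x=y$, both sides equal $1$.

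Now define the normal operators
\[
   A=N^{-1/2}\sum_xe^{\ii k'\cdot x}(n_x-\rho),\qquad
   B=N^{-1/2}\sum_xe^{-\ii k'\cdot x}\,Y_x .
\]
We have $\Tr RA^*A=S^L(k')$. By (\ref{yy}) and the lower bound in
(\ref{irbound}),
\begin{equation}\label{bb}
   \Tr RB^*B\;=\;1-2\rho-\frac2L\sum_{k_d}(1-\cos k_d)\hat F(k)
   \;\leq\;1+\frac4L\sum_{q_d}\frac1{\ve(q)}\;\leq\;\frac C{|q'|}\, .
\end{equation}
The last step uses $\ve(q)\geq c|q|^2$ and $|q'|\geq2\pi/L$. Finally,
$[A,B]=\ii\bar X$, where $\bar X=N^{-1}\sum_xX_x$. The Cauchy--Schwarz
inequality gives
\[
   2M\;=\;\bigl|\Tr R[A,B]\bigr|\;\leq\;
   2\,\bigl(\Tr RA^*A\bigr)^{1/2}\bigl(\Tr RB^*B\bigr)^{1/2},
\]
and the assertion follows. \qed \smallskip

Let $\Phi_n=\sum_{x\in\{1,\dots,n\}^{d-1}}(-1)^xn_d(x,0)$. Up to an additive
constant, this is the flux through a horizontal cube of side $n$.

\begin{theorem}\label{pinch}
Let $d\geq3$. There are positive constants $c$, $C$ and $\kappa_0$ such that
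every close-packing state has the following properties.
\begin{enumerate}
\item For almost all $q$ with $|q'|\leq\kappa_0$,
\begin{equation}\label{main}
   c\,\frac{|q'|^2}{|q|^2}\;\leq\;s_{dd}(\bs\pi+q)\;\leq\;
   C\,\frac{|q'|^2}{|q|^2}\, .
\end{equation}
\item $C_{dd}(te_d)\geq c\,t^{-d}$ for all even $t\geq2$.
\item $c\,n^{d-2}\log n\leq\operatorname{Var}\Phi_n\leq C\,n^{d-2}\log n$ for
all $n\geq2$.
\end{enumerate}
In particular, $s_{dd}$ has no version that is continuous at $\bs\pi$, and the
dimer correlations are not absolutely summable.
\end{theorem}
{\sc Proof}: Write $\kappa=|q'|$. For $\kappa\leq1$ and any $j$, the sum that
defines $\ve_j(k)$ contains an index $i<d$, because $d\geq3$. Thus
$\ve_j(k)\geq2+2\cos1>3$, and $s_{jj}(k)\leq2$ by (\ref{sbound}). The
constraint (\ref{cover}) and the Cauchy--Schwarz inequality give, for each $j$,
the inequality of measures
\begin{equation}\label{gauss}
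   |1+e^{\ii k_j}|^2\,\sigma_{jj}\;\leq\;
   (d-1)\sum_{i\neq j}|1+e^{\ii k_i}|^2\,\sigma_{ii}\, .
\end{equation}
For $j=d$ and $\kappa\leq1$, it yields $q_d^2\,s_{dd}\leq C\kappa^2$. Together
with $s_{dd}\leq2$, this is the upper bound in (\ref{main}), for all
$\kappa\leq1$. From Propositions~\ref{lro} and \ref{lower}, we also know that
\begin{equation}\label{mass}
   S(k')\;\geq\;c_1\kappa\qquad\text{almost everywhere},
\end{equation}
with some $c_1>0$ that depends on $d$ only.

Next, we show that $s_{dd}$ has the Markov form (\ref{poisson}) in the variable
$q_d$. Let
\[
   w_{k'}(t)\;=\;\frac1{2\pi}\int_{-\pi}^{\pi}s_{dd}(\bs\pi+q)\,
   e^{\ii tq_d}\,dq_d ,
\]
which is real and even in $t$. Given the dimers across a cut, the two halves of
the torus are independent, and their laws are mirror images of each other. So
$\EE\bigl[\Psi\cdot\overline{\Psi\circ\theta}\,\bigr]\geq0$ for every local
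function $\Psi$ of the $n_d(x,t)$ with $t\geq0$, where $\theta$ sends
$n_d(x,t)$ to $n_d(x,-t)$. This inequality passes to the limit. Apply it to
\[
   \Psi\;=\;\sum_{t\geq0}\sum_x(-1)^t\,v_t\,f(x)
   \bigl(n_d(x,t)-\tfrac1{2d}\bigr),
\]
with finitely supported $f$ and finitely many rational $v_t$. The result is
\[
   \int|\hat f(k')|^2\sum_{t,t'\geq0}v_tv_{t'}\,w_{k'}(t+t')\,dk'\;\geq\;0 .
\]
The functions $|\hat f|^2$ are dense among the non-negative continuous
functions. Hence the Hankel matrix $\bigl(w_{k'}(t+t')\bigr)$ is positive
semidefinite for almost every $k'$. By Hamburger's theorem \cite{Akhiezer}, the
$w_{k'}(t)$, $t\geq0$, are the moments of a positive measure $\nu=\nu_{k'}$ on
$\RR$. These moments tend to zero by the Riemann--Lebesgue lemma, so $\nu$ is
carried by $(-1,1)$. From (\ref{poisson}), we get
\begin{equation}\label{markov}
   s_{dd}(\bs\pi+q)\;=\;\int
   \frac{1-\lambda^2}{(1-\lambda)^2+2\lambda(1-\cos q_d)}\;\nu(d\lambda)
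\end{equation}
almost everywhere.

The total mass of $\nu$ is $S(k')\geq c_1\kappa$. For $\kappa\leq1$, the upper
bounds locate this mass. First,
\[
   \int(1-\lambda)\,\nu(d\lambda)\;=\;\frac1{2\pi}\int_{-\pi}^{\pi}
   (1-\cos q_d)\,s_{dd}(\bs\pi+q)\,dq_d\;\leq\;C\kappa^2 .
\]
Second, letting $q_d\to0$ in (\ref{markov}) and using Fatou's lemma,
\[
   \int\frac{1+\lambda}{1-\lambda}\,\nu(d\lambda)\;\leq\;2 .
\]
For $K\geq1$, the set where $1-\lambda>K\kappa$ thus has mass at most
$C\kappa/K$, and the set where $1-\lambda<\kappa/K$ has mass at most
$2\kappa/K$. We fix $K$, depending only on $d$, so large that
\begin{equation}\label{window}
   \nu\bigl(\{\lambda:\kappa/K\leq1-\lambda\leq K\kappa\}\bigr)\;\geq\;
   c_1\kappa/2 ,
\end{equation}
and we put $\kappa_0=1/2K$. For $\kappa\leq\kappa_0$, the kernel in
(\ref{markov}) is at least $(\kappa/K)/(K^2\kappa^2+q_d^2)$ on this set. This
proves the lower bound in (\ref{main}).

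For even $t$, we have $C_{dd}(te_d)=\iint\lambda^t\,\nu_{k'}(d\lambda)\,dk'$,
with a non-negative integrand. Keep only $\kappa\leq1/(2Kt)$ and the set in
(\ref{window}), where $\lambda^t\geq(1-\frac1{2t})^t\geq\frac12$. This leaves
at least $c\int_{\kappa\leq1/(2Kt)}\kappa\,dq'\geq c\,t^{-d}$, which is the
second assertion.

For the third, put $\Delta_n(\vartheta)=\sin^2(n\vartheta/2)/\sin^2(\vartheta/2)$,
so that
\[
   \operatorname{Var}\Phi_n\;=\;\int S(k')\prod_{i<d}\Delta_n(q_i)\,dk' .
\]
On the ball $|k'|\leq1$, the product is bounded, and this region contributes at
most $C$. Elsewhere, $S(k')\leq C|q'|$. This follows from the upper bound in
(\ref{main}) if $|q'|\leq1$, and from (\ref{sbound}) otherwise. Together with
(\ref{mass}), we see that the variance is comparable to
$\int\sum_{l<d}|q_l|\prod_{i<d}\Delta_n(q_i)\,dq'$. Over $[-\pi,\pi]$, the
integral of $\Delta_n(\vartheta)$ is $2\pi n$, and that of
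$|\vartheta|\Delta_n(\vartheta)$ is comparable to $\log n$. This proves the
third assertion.

By (\ref{main}), $s_{dd}$ is bounded below on the cone $|q_d|\leq|q'|$ near
$q=0$, and arbitrarily small on narrow cones around the $q_d$-axis. So it has
no continuous version, and $C_{dd}$ cannot be absolutely summable.
\qed \smallskip

{\sc Remark}: If the flux were the curl of a field with short-range
correlations, the variance of $\Phi_n$ would be of the order of the perimeter
$n^{d-2}$. The extra logarithm is what one finds for the divergence-free
Gaussian field proposed in \cite{HKMS}.

\subsection*{Addendum: Tori without vacancies}

The vacancies served two purposes. They gave mixing, and they made $M$
positive. The second can be achieved without them, so the pinch points are also
present in the ensemble with $m=0$.

\begin{theorem}\label{torus}
Let $d\geq3$, and let $\mu$ be any weak limit of the uniform measures
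$\mu_{L,0}$ on the domino tilings of even tori. The singular part of
$\sigma_{jj}$ is carried by the two points $0$ and $\pi e_j$. In particular, no
$\sigma_{ij}$ has a singular continuous part. Moreover, (\ref{sbound}) and all
assertions of Theorem~\ref{pinch} hold for $\mu$.
\end{theorem}
{\sc Proof}: Proposition~\ref{upper} gives (\ref{sbound}) and confines the
singular part of $\sigma_{jj}$ to $\ell_j$. For $i\neq j$, the null set
$\ell_j\setminus\{0\}$ is disjoint from $\ell_i$, so $\sigma_{ii}$ gives it no
mass. By (\ref{gauss}), $\sigma_{jj}$ can charge $\ell_j\setminus\{0\}$ only
where $k_j=\pi$.

We now prove (\ref{mass}). Here $M=0$ and $\rho=1/2d$. Also, $F$ vanishes on
even sites, so $\hat F(\bs\pi)=-\hat F(0)$. Keeping these two modes in
(\ref{nn}) and estimating the others as before, we find
$\liminf2L^{-d}\hat F(0)\geq b_d$.

In the notation of the proof of Proposition~\ref{lower}, $\Tr RX_xX_y$ is given
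by (\ref{yy}) with a plus sign in front of $2F(x-y,0)$. By (\ref{irbound}),
$\hat F(0,k_d)\geq-C$ for all $k_d$. Therefore,
\[
   \Tr R\bar X^2\;\geq\;2L^{-d}\sum_{k_d}(1+\cos k_d)\,\hat F(0,k_d)
   \;\geq\;2b_d-o(1).
\]
Replace $B$ by $B'=B\bar X$. Since $[A,\bar X]=-\ii N^{-1}B^*$, we have
\[
   [A,B']\;=\;\ii\bar X^2-\ii N^{-1}BB^* .
\]
By (\ref{bb}), the expectation of the last term is $O(L/N)=o(1)$, uniformly in
$q'\neq0$. Furthermore, $\|\bar X\|\leq1$ and $\|[B,\bar X]\|\leq2N^{-1/2}$.
So the expectations of $B'B'^*$ and $B'^*B'$ are both at most $C/|q'|$. The
Cauchy--Schwarz inequality now gives $S^L(k')\geq c|q'|$ for large $L$, and
(\ref{mass}) follows.

The proof of Theorem~\ref{pinch} then applies, with the test functions
$|\hat f|^2$ approximating continuous functions that vanish near $k'=0$. The
possible atoms at $0$ and $\pi e_d$ add a non-negative amount to
$C_{dd}(te_d)$ for even $t$, and a bounded non-negative amount to
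$\operatorname{Var}\Phi_n$. \qed

\subsection*{Outlook}

For the close-packing states, we have obtained the absence of crystalline
order, the spectral type, and the pinch point profile up to constant factors.
The full prediction of \cite{HKMS} goes further. It asks for an exact
asymptotic form with a single stiffness constant, and for a Gaussian scaling
limit of the flux. We have proved neither. In direct space, we have the dipolar
lower bound along the axes, but no matching upper bound. This would require
better control near the points $\pi e_j$ and $0$, where (\ref{sbound})
degenerates.

We also do not know whether the measure of maximal entropy is unique, compare
\cite{CSW}. If it is, all limits considered above coincide, and the atoms
allowed by Theorem~\ref{torus} are absent. Finally, our use of reflections ties
the argument to the cubic lattice. The pinch points of ice and spin ice, whose
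underlying lattices lack the necessary mirror planes, will need a further idea.

\end{document}
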